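\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pr}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\LL}{\mathcal L}

\title[The complex S-inequality]{The complex S-inequality for Gaussian measures of dilates of convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The complex S-conjecture asks whether, among rotation invariant convex sets in $\C^n$ of a given Gaussian measure, cylinders grow most slowly under dilation. We prove that the answer is affirmative in every dimension. The same sharp inequality holds for the sublevel sets of every plurisubharmonic function of logarithmic growth.
\end{abstract}
\maketitle

\section{Introduction}

The S-conjecture, formulated by Shepp in 1969, concerns the growth of Gaussian measure under dilations. Let $K$ be an origin symmetric closed convex set in $\R^n$, and let $S$ be a symmetric strip of the same standard Gaussian measure. Is the measure of $tK$ at least that of $tS$ for all $t\ge1$? After the partial results of \cite{SZ} and \cite{KS}, Lata{\l}a and Oleszkiewicz \cite{LO} proved that it is.

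Our subject is the complex counterpart of this theorem. Let $\gamma_n$ be the probability measure on $\C^n$ with density $\pi^{-n}e^{-|z|^2}$, and write $\gamma=\gamma_1$. A set $K\subset\C^n$ is {\it rotation invariant} if $e^{i\theta}K=K$ for all $\theta\in\R$. Rotation invariant convex bodies are the unit balls of complex norms. The part of the strip is now played by the cylinder
$$Z=\{z\in\C^n:\ |z_1|\le p\},\qquad 1-\gamma_n(tZ)=e^{-t^2p^2}.$$
The complex S-conjecture, which goes back to Pe{\l}czy\'nski (see \cite{Tk}, \cite{NT1}), says that $\gamma_n(tK)\ge\gamma_n(tZ)$ for $t\ge1$ whenever $K$ is closed, convex, rotation invariant and $\gamma_n(K)=\gamma_n(Z)$. In other words,
\begin{equation}\label{S}
1-\gamma_n(tK)\le\big(1-\gamma_n(K)\big)^{t^2},\qquad t\ge1.
\end{equation}

Tkocz \cite{Tk} adapted the method of \cite{LO} and proved (\ref{S}) as long as $\gamma_n(tK)$ stays below a constant $c>0.64$. Nayar and Tkocz \cite{NT1} proved it for complete Reinhardt sets, which are invariant under independent rotations of the coordinates. Their argument proceeds one coordinate at a time and uses the fact that the coordinate sections of such sets are centered discs. To our knowledge, the general case has remained open.

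We prove the conjecture, and we show that neither convexity nor symmetry is needed once it is stated for functions. Denote by $\LL(\C^n)$ the {\it Lelong class} of plurisubharmonic functions $u\not\equiv-\infty$ on $\C^n$ for which $u(z)-\log(1+|z|)$ is bounded above. Our main result is that for every $u\in\LL(\C^n)$,
\begin{equation}\label{main}
\gamma_n\{u>s+\log t\}\le\gamma_n\{u>s\}^{t^2},\qquad s\in\R,\ t\ge1.
\end{equation}
Equality holds for $u=\log|z_1|$. The logarithm of a complex norm gives (\ref{S}). The logarithm of a holomorphic polynomial, divided by its degree, gives sharp distribution and moment inequalities for polynomials.

Our setting and one step of our proof have a parallel in the solution of the complex Busemann--Petty problem by Koldobsky, K\"onig and Zymonopoulou \cite{KKZ}. There, rotation invariance makes the two real directions of a complex line act as one, and the problem is decided by the Laplacian of a section function along that line. We work with Gaussian averages of translates, in place of volumes of parallel sections. These averages depend on the covariance only through their Laplacians along complex lines, and their gradient along such a line is a single complex number. In complex dimension at least two, the line can be chosen so that this number vanishes. A maximum principle then reduces (\ref{main}) to $n=1$.

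The resulting planar sets are no longer symmetric, and most of the work lies in treating them. In Theorem \ref{connection} we connect (\ref{main}) with an isoperimetric inequality in the Gaussian plane. We prove that inequality in Theorem \ref{iso}. Section 2 contains the necessary potential theory.

Several of our tools have predecessors. The reduction to lines is a deterministic form of Eldan's stochastic localization \cite{El}, whose complex version is due to Klartag \cite{Kl}. Maximum principles of a similar kind appear in Borell's proof of the Ehrhard inequality \cite{Bo}. The level set argument follows the pattern of Talenti \cite{Ta}, Nicola and Tilli \cite{NiT} and Kulikov \cite{Ku}. For other inequalities of dilation type see \cite{Br}, \cite{CW}, \cite{NSV}, \cite{NT2}.

\section{Elements of potential theory in the plane}

We write $dA$ for area and $dl$ for arc length in $\C$, and $\Delta=4\partial\bar\partial$ for the Laplacian. Smooth means infinitely differentiable.

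A nonempty open set $C\subset\C$ is {\it admissible} if it is a finite union of smoothly bounded Jordan domains with disjoint closures. Let $v$ be a smooth subharmonic function on $\C$ or on an admissible set, and let $s$ be a regular value for which $\{v\le s\}$ is compact and nonempty. Then $\{v<s\}$ is admissible, because a hole in one of its components would contradict the maximum principle.

The {\it torsion function} $\tau$ of an admissible set $C$ is the solution of
$$\Delta\tau=4\ \text{ in } C,\qquad \tau=0\ \text{ on }\partial C.$$
It is negative and real analytic in $C$, and smooth up to the boundary. We shall compare its boundary gradient with that of a function from the Lelong class, by means of the exponential transform studied by Gustafsson and Putinar \cite{GP1}, \cite{GP2}.

Let $S\subset\C$ be a bounded set of positive area. We say that $S$ is of the {\it first type} if it misses a neighborhood of the origin, and of the {\it second type} if it contains a punctured neighborhood of the origin. Put
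$$m_2(S)=\frac1\pi\int_S dA,\qquad m_1(S)=\frac1\pi\int_S\frac{dA(\xi)}{\bar\xi}.$$
For the first and the second type, respectively, put
$$m_0(S)=\frac1\pi\int_S\frac{dA(\xi)}{|\xi|^2},\qquad
m_0(S)=2\log\eta+\frac1\pi\int_{S\cap\{|\xi|>\eta\}}\frac{dA(\xi)}{|\xi|^2}.$$
The last expression does not depend on the small number $\eta>0$. For the disc with center $c$ and radius $\rho$, integration in polar coordinates gives $m_2=\rho^2$ and
\begin{equation}\label{discs}
\begin{array}{lll}
m_0=-\log(1-\rho^2/|c|^2),& m_1=\rho^2/\bar c,&\text{if }\rho<|c|,\\[1mm]
m_0=\log(\rho^2-|c|^2),& m_1=c,&\text{if }\rho>|c|.
\end{array}
\end{equation}
The exterior and interior exponential transforms of an admissible set $C$ are
$$E_C(z)=e^{-m_0(C-z)},\quad z\notin\overline C,\qquad\qquad \Phi_C(z)=e^{m_0(C-z)},\quad z\in C.$$
For the disc above, $E=1-\rho^2/|z-c|^2$ and $\Phi=\rho^2-|z-c|^2$.

Properties of the following kind go back to \cite{GP1}, \cite{GP2}; see also \cite{Tka}. We give a full proof of the version we need.

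\begin{pr}\label{exp}
Let $C$ be admissible. Then $\log(1-E_C)$ is subharmonic outside $\overline C$, and $\Delta\Phi_C\le-4$ in $C$. If $\mathbf n$ is the outer unit normal at $x\in\partial C$, then
$$\lim_{\varepsilon\to0+}\varepsilon^{-2}E_C(x+\varepsilon\mathbf n)\,\Phi_C(x-\varepsilon\mathbf n)=4.$$
\end{pr}

\begin{proof}
Let $B$ be a disc with center $c$ and radius $\rho$, of the same type as $S$ and with the same $m_0$ and $m_1$. Integrating the nonnegative function
$$(\mathbf 1_S-\mathbf 1_B)\frac{|\xi-c|^2-\rho^2}{|\xi|^2}
=(\mathbf 1_S-\mathbf 1_B)\Big(1-2\,{\rm Re}\,\frac{\bar c}{\bar\xi}+\frac{|c|^2-\rho^2}{|\xi|^2}\Big),$$
we get $m_2(S)\ge\rho^2$. By (\ref{discs}), such a disc exists, except when $S$ is of the first type and $m_1=0$. Solving for $\rho$, we obtain for the first and the second type, respectively,
\begin{equation}\label{moments}
|m_1|^2\le(1-e^{-m_0})\,m_2,\qquad |m_1|^2+e^{m_0}\le m_2.
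\end{equation}
The first inequality is trivial in the exceptional case.

For $z\notin\overline C$, let $S=\{1/(\zeta-z):\zeta\in C\}$. This set is of the first type, and
$$M(z):=m_0(S)=\frac1\pi\int_C\frac{dA(\zeta)}{|\zeta-z|^2}=-\log E_C(z).$$
Differentiating under the integral and changing variables, we find that $\partial M=m_1(S)$ and $\partial\bar\partial M=m_2(S)$. Hence
$$\partial\bar\partial\log(1-e^{-M})=\frac{e^{-m_0}}{(1-e^{-m_0})^2}\Big((1-e^{-m_0})m_2-|m_1|^2\Big)\ge0.$$

For $z\in C$, let $S=\{1/(\zeta-z):\zeta\notin C\}$. This set is of the second type, and
$$M(z):=m_0(S)=\lim_{R\to\infty}\Big(\frac1\pi\int_{\{|\zeta-z|<R\}\setminus C}\frac{dA(\zeta)}{|\zeta-z|^2}-2\log R\Big)=-\log\Phi_C(z).$$
The limit is unchanged if the large disc is centered at the origin. The integrals of the derivatives over $\C\setminus C$ converge absolutely, so again $\partial M=m_1(S)$ and $\partial\bar\partial M=m_2(S)$. By (\ref{moments}),
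$$\partial\bar\partial\Phi_C=e^{-m_0}(|m_1|^2-m_2)\le-1.$$

The last statement is clear for discs. In general, take a disc $B\subset C$ tangent to $\partial C$ at $x$, and put $z_\pm=x\pm\varepsilon\mathbf n$. Then
$$\log\frac{E_C(z_+)\Phi_C(z_-)}{E_B(z_+)\Phi_B(z_-)}
=\frac1\pi\int_{C\setminus B}\Big(\frac1{|\zeta-z_-|^2}-\frac1{|\zeta-z_+|^2}\Big)dA(\zeta).$$
Let $a,b$ be the tangential and normal coordinates of $\zeta-x$. Near $x$, the set $C\setminus B$ lies in a region $|b|\le {\rm const}\cdot a^2$. Both fractions are at most $a^{-2}$, which is integrable there. By dominated convergence, the integral tends to zero.
\end{proof}

\begin{lemma}\label{grad}
Let $u\in\LL(\C)$ be smooth and tend to $+\infty$ at infinity. Let $s>\min u$ be a regular value, and let $\tau$ be the torsion function of $C=\{u<s\}$. Then
$$|\nabla u|\,|\nabla\tau|\le2\quad\text{on }\partial C.$$
\end{lemma}

\begin{proof}
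The function $v=u-s+\frac12\log(1-E_C)$ is subharmonic outside $\overline C$. It is bounded above, since $1-E_C(z)=O(|z|^{-2})$ at infinity. Since $v\le u-s$, its upper limits on $\partial C$ are nonpositive. The maximum principle gives $v\le0$, that is,
$$1-e^{-2(u-s)}\le E_C\quad\text{outside }\overline C.$$
The function $\Phi_C+\tau$ is superharmonic in $C$ and has nonnegative lower limits on $\partial C$. Therefore $-\tau\le\Phi_C$ in $C$.

Evaluate the first inequality at $x+\varepsilon\mathbf n$ and the second at $x-\varepsilon\mathbf n$. Multiply them, divide by $\varepsilon^2$ and let $\varepsilon\to0$. By Proposition \ref{exp}, $2|\nabla u(x)|\,|\nabla\tau(x)|\le4$.
\end{proof}

\section{Connection with an isoperimetric inequality}

Let $\varphi(w)=\pi^{-1}e^{-|w|^2}$ be the density of $\gamma$. For an admissible set $C$, put
$$G(C)=1-\gamma(C),\qquad P(C)=\int_{\partial C}\varphi\,dl,\qquad Q(C)=\int_C(1-|w|^2)\,d\gamma(w).$$
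We are interested in the inequality
\begin{equation}\label{I}
P(C)^2\ge4\,G(C)\,Q(C).
\end{equation}
For the centered disc of radius $r$ we have $G=e^{-r^2}$, $P=2re^{-r^2}$ and $Q=r^2e^{-r^2}$, so (\ref{I}) is an equality.

\begin{theorem}\label{connection}
If (\ref{I}) holds for all admissible sets, then (\ref{main}) holds for all $n$ and all $u\in\LL(\C^n)$.
\end{theorem}

The proof rests on two lemmas. The first one reduces the dimension.

\begin{lemma}\label{loc}
Let $f,g:\C^n\to[0,1]$ be smooth functions equal to $1$ outside a compact set, and let $\kappa\ge1$. Suppose that for all $a,v\in\C^n$,
$$\int_\C g(a+wv)\,d\gamma(w)\le\Big(\int_\C f(a+wv)\,d\gamma(w)\Big)^\kappa.$$
Then $\int g\,d\gamma_n\le\big(\int f\,d\gamma_n\big)^\kappa$.
\end{lemma}

\begin{proof}
For $a\in\C^n$ and a positive semidefinite Hermitian matrix $\Sigma$, put
$$F(a,\Sigma)=\int f(a+\Sigma^{1/2}z)\,d\gamma_n(z),$$
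and define $\widetilde F$ in the same way with $g$ in place of $f$. These functions are continuous, and smooth in $a$.

If $v$ is in the range of $\Sigma$, then $\Sigma+\eta vv^*\ge0$ for all small real $\eta$. Adding an independent Gaussian vector along $\C v$ adds a multiple of $vv^*$ to the covariance. So we have the heat equation
\begin{equation}\label{heat}
\frac{d}{d\eta}F(a,\Sigma+\eta vv^*)\Big|_{\eta=0}
=\frac{\partial^2}{\partial w\,\partial\bar w}F(a+wv,\Sigma)\Big|_{w=0},
\end{equation}
and the same holds for $\widetilde F$.

Fix $\varepsilon>0$ and consider
$$\Psi(a,\Sigma)=\widetilde F(a,\Sigma)-F(a,\Sigma)^\kappa-\varepsilon\big(|a|^2+2\,{\rm tr}\,\Sigma\big).$$
Suppose that $\Psi$ takes a positive value. Then it attains a positive maximum at some point $(a,\Sigma)$. By hypothesis, $\Sigma$ has rank at least two. In particular $F(a,\Sigma)>0$.

The map $v\mapsto\partial_wF(a+wv,\Sigma)|_{w=0}$ is a complex linear functional, so it vanishes at some unit vector $v$ in the range of $\Sigma$. For this $v$, denote the common value in (\ref{heat}) by $A$, and its analogue for $\widetilde F$ by $\widetilde A$. The derivative of $\Psi(a,\Sigma+\eta vv^*)$ vanishes at $\eta=0$, which means that
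$$\widetilde A-\kappa F^{\kappa-1}A=2\varepsilon.$$
Because $\partial_wF=0$, we get
$$\frac{\partial^2}{\partial w\,\partial\bar w}\Psi(a+wv,\Sigma)\Big|_{w=0}
=\widetilde A-\kappa F^{\kappa-1}A-\varepsilon=\varepsilon>0.$$
This is impossible at a maximum. Hence $\Psi\le0$ everywhere. Take $a=0$, $\Sigma={\rm Id}$, and let $\varepsilon\to0$.
\end{proof}

The second lemma integrates (\ref{I}) over the level sets of the torsion function.

\begin{lemma}\label{torsion}
Suppose that (\ref{I}) holds for all admissible sets. Then every admissible set $C$, with torsion function $\tau$, satisfies
$$\frac14\int_{\partial C}|\nabla\tau|\,\varphi\,dl\ \ge\ G(C)\log\frac1{G(C)}.$$
\end{lemma}

\begin{proof}
Let $s_0=\min\tau$. For $s\in[s_0,0]$, put $C_s=\{\tau<s\}$ and
$$G(s)=1-\gamma(C_s),\qquad Q(s)=\int_{C_s}(1-|w|^2)\,d\gamma,\qquad\Lambda(s)=-\log G(s).$$
These functions are continuous, since the level sets of $\tau$ have area zero. Define
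$$I(s)=1-G(s)-\int_{s_0}^sQ(y)\,dy.$$
We have $\Delta\varphi=4(|w|^2-1)\varphi$. So Green's formula and Fubini's theorem show that, for $s=0$ and for every regular value $s\in(s_0,0)$,
$$\frac14\int_{\partial C_s}|\nabla\tau|\,\varphi\,dl
=\gamma(C_s)-\int_{C_s}(s-\tau)(1-|w|^2)\,d\gamma=I(s).$$
We must prove that $J(0)\ge0$, where
$$J(s)=I(s)-G(s)\Lambda(s)=1-\int_{s_0}^sQ(y)\,dy-G(s)\big(1+\Lambda(s)\big).$$
The function $x(1-\log x)$ increases on $(0,1]$. Hence $J$ is the sum of a Lipschitz function and a continuous nondecreasing function. Also, $J(s_0)=0$.

Suppose that $J(0)<0$, and let $s_1$ be the last zero of $J$. At a regular value $s\in(s_1,0)$ we have $0<I<G\Lambda$. The coarea formula, the Cauchy--Schwarz inequality and (\ref{I}) give
$$-G'(s)=\int_{\partial C_s}\frac{\varphi}{|\nabla\tau|}\,dl\ \ge\ \frac{P(C_s)^2}{4I}\ \ge\ \frac{G\max(Q,0)}{I}\ \ge\ \frac{\max(Q,0)}{\Lambda}.$$
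Therefore $J'=-Q-\Lambda G'\ge0$ at such $s$. By Sard's theorem this holds almost everywhere on $(s_1,0)$. It follows that $J(0)\ge J(s_1)+\int_{s_1}^0J'\ge0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connection}]
Assume first that $u$ is smooth and tends to $+\infty$ at infinity.

Let $n=1$. Put $G(s)=\gamma\{u>s\}$ and $\Lambda=-\log G$. For $s>\min u$ we have $0<\Lambda(s)<\infty$. At a regular value $s$, Lemmas \ref{grad} and \ref{torsion}, applied to $C=\{u<s\}$, give
$$-G'(s)=\int_{\partial C}\frac{\varphi}{|\nabla u|}\,dl\ \ge\ \frac12\int_{\partial C}|\nabla\tau|\,\varphi\,dl\ \ge\ 2G(s)\Lambda(s).$$
So the nondecreasing function $\log\Lambda$ has derivative at least $2$ almost everywhere. Hence $\Lambda(s+\log t)\ge t^2\Lambda(s)$, which is (\ref{main}) for $s>\min u$. The case $s=\min u$ follows by right continuity, and the case $s<\min u$ is trivial.

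Now let $n$ be arbitrary, and fix $\eta>0$. Composing $u$ with smooth cutoff functions, we get smooth $f$ and $g$ with
$$\mathbf 1_{\{u>s\}}\le f\le\mathbf 1_{\{u>s-\eta\}},\qquad
\mathbf 1_{\{u>s+\log t+\eta\}}\le g\le\mathbf 1_{\{u>s+\log t\}}.$$
If $v\ne0$, the function $w\mapsto u(a+wv)$ is smooth, belongs to $\LL(\C)$ and tends to $+\infty$. By the case $n=1$, the hypothesis of Lemma \ref{loc} holds with $\kappa=t^2$. It also holds for $v=0$, since $g(a)>0$ implies $f(a)=1$. Thus
$$\gamma_n\{u>s+\log t+\eta\}\le\gamma_n\{u>s-\eta\}^{t^2}.$$
Replace $s$ by $s+\eta$ and let $\eta\to0$ to get (\ref{main}).

Finally, let $u\in\LL(\C^n)$ be arbitrary. Let $\chi_k$ be a smooth radial probability density supported in the ball of radius $1/k$, and put
$$u_k=\Big(1-\frac1k\Big)\big(\max(u,-k)*\chi_k\big)+\frac1{2k}\log(1+|z|^2).$$
These functions are smooth, belong to $\LL(\C^n)$ and tend to $+\infty$ at infinity. They converge to $u$ pointwise, by the submean inequality and upper semicontinuity. For $s'>s$, Fatou's lemma gives
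$$\gamma_n\{u>s'+\log t\}\le\limsup_{k\to\infty}\gamma_n\{u_k>s'\}^{t^2}\le\gamma_n\{u>s\}^{t^2}.$$
Letting $s'\downarrow s$ completes the proof.
\end{proof}

\section{The solution of the problem}

It remains to prove (\ref{I}). We shall find $\lambda>0$ such that
\begin{equation}\label{bonn}
\lambda P(C)\ge\lambda^2G(C)+Q(C).
\end{equation}
For small sets near the origin, this has the form of Bonnesen's inequality between length and area. The proof compares $dl$ with a suitable combination of the radial and angular differentials, and it leads to the following one-dimensional estimate.

\begin{lemma}\label{action}
Let $\lambda,\delta,r_0>0$ and $b>\max(r_0,\lambda)$ satisfy $(b-\lambda)e^{-b^2/2}=\delta$, and suppose that either
$${\rm (a)}\ \ (\lambda-r_0)e^{-r_0^2/2}=\delta\qquad\text{or}\qquad{\rm (b)}\ \ (\lambda+r_0)e^{-r_0^2/2}=\delta.$$
Let $\alpha:[r_0,b]\to[0,\pi]$ satisfy
\begin{equation}\label{alpha}
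\lambda^2+r^2-2\lambda r\cos\alpha(r)=\delta^2e^{r^2}.
\end{equation}
Then
$$T:=\frac{2\lambda}\pi\int_{r_0}^be^{-r^2}\sin\alpha(r)\,dr$$
is at least $\delta^2$ in case {\rm (a)}, and at least $\lambda^2$ in case {\rm (b)}.
\end{lemma}

\begin{proof}
Put $x=r^2$, $x_0=r_0^2$, $x_1=b^2$ and $D(x)=\delta^2e^x$. Let
\begin{align*}
H(x,y)&=\big(y-(\sqrt x-\lambda)^2\big)\big((\sqrt x+\lambda)^2-y\big)\\
&=-y^2+2y(x+\lambda^2)-(x-\lambda^2)^2.
\end{align*}
By (\ref{alpha}), $H(x,D(x))=4\lambda^2r^2\sin^2\alpha$. Therefore
\begin{equation}\label{T}
T=\frac{\delta^2}{2\pi}\int_{x_0}^{x_1}\frac{\sqrt{H(x,D(x))}}{x\,D(x)}\,dx.
\end{equation}
For fixed $x$, the function $y\mapsto H(x,y)/y^2$ increases for $0<y\le\mu(x)$ and decreases for $y\ge\mu(x)$, where
$$\mu(x)=\frac{(x-\lambda^2)^2}{x+\lambda^2}.$$
For $x>0$ with $x\ne\lambda^2$, we have
\begin{equation}\label{mu}
(\sqrt x-\lambda)^2<\mu(x)<(\sqrt x+\lambda)^2.
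\end{equation}
The plan is to replace $D$ in (\ref{T}) by an affine function that is everywhere farther from $\mu$.

We have $D(\lambda^2)>0=\mu(\lambda^2)$ and, by (\ref{mu}), $D(x_1)<\mu(x_1)$. The ratio $\mu/D$ is log-concave on $(\lambda^2,\infty)$. So there is $q\in(\lambda^2,x_1)$ such that $D(q)=\mu(q)$, $D>\mu$ on $[\lambda^2,q)$, and $D\le\mu$ on $[q,x_1]$. On $[0,\lambda^2]$ the function $\mu$ decreases, while $D$ increases.

In case (a), $x_0<\lambda^2$ and $D(x_0)<\mu(x_0)$. Let $p$ be the unique point of $(x_0,\lambda^2)$ at which $D=\mu$.

In case (b), the log-concave function $(r+\lambda)e^{-r^2/2}$ equals $\delta$ at $r_0$ and exceeds $\delta$ at $b>r_0$. So its value $\lambda$ at zero is less than $\delta$. Hence $D>\mu$ on $[0,q)$, and we put $p=0$. Here $x_0<q$, since $D(x_0)>\mu(x_0)$ by (\ref{mu}).

In both cases, let $\ell(x)=\ell_0+\ell_1x$ be the affine function that agrees with $D$ at $p$ and $q$. By the convexity of $D$,
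\begin{equation}\label{between}
\mu\le D\le\ell\ \text{ on }[p,q],\qquad \ell\le D\le\mu\ \text{ on }[x_0,x_1]\setminus[p,q].
\end{equation}
Clearly $\ell_1>0$. Also $\ell_1<1$, because $\ell(\lambda^2)>0$ and $\ell(x_1)\le(b-\lambda)^2<x_1-\lambda^2$.

The polynomial $N(x)=H(x,\ell(x))$ is quadratic, with leading coefficient $-(1-\ell_1)^2$. It is positive at $q$, by (\ref{mu}). It is nonpositive at $x_1$, since $\ell(x_1)\le(b-\lambda)^2$. It is also nonpositive at $x_0$, since $\ell(x_0)\le(r_0-\lambda)^2$ in case (a) and $\ell(x_0)\ge(r_0+\lambda)^2$ in case (b). So its roots satisfy $x_0\le x_-<x_+\le x_1$.

On $[x_-,x_+]$ we have $\ell\ge(\sqrt x-\lambda)^2$, and $\ell(\lambda^2)>0$. Hence the zero $c=-\ell_0/\ell_1$ of $\ell$ is less than both $x_-$ and $\lambda^2$. By (\ref{T}), (\ref{between}) and the monotonicity of $H/y^2$,
$$T\ge\frac{\delta^2}{2\pi}\int_{x_-}^{x_+}\frac{\sqrt{N(x)}}{x\,\ell(x)}\,dx.$$

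To compute this integral, we use the elementary formula
$$\frac1\pi\int_{x_-}^{x_+}\frac{\sqrt{N(x)}}{x-d}\,dx=(1-\ell_1)\Big(\frac{x_-+x_+}2-d\Big)-\sqrt{-N(d)},\qquad d<x_-,$$
with $d=0$ and $d=c$. We have $N(0)=-(\lambda^2-\ell_0)^2$ and $N(c)=-(\lambda^2-c)^2$. If $\ell_0\ne0$, then $\frac1{x\ell(x)}=\frac1{\ell_0}\big(\frac1x-\frac1{x-c}\big)$, and we get
\begin{align*}
\frac1{2\pi}\int_{x_-}^{x_+}\frac{\sqrt{N(x)}}{x\,\ell(x)}\,dx
&=\frac{(1-\ell_1)c-|\lambda^2-\ell_0|+\lambda^2-c}{2\ell_0}\\
&=\frac{\ell_0+\lambda^2-|\lambda^2-\ell_0|}{2\ell_0}.
\end{align*}
In case (a), $\ell_0<\ell(x_0)<\lambda^2$, so the value is $1$. By continuity this remains true when $\ell_0=0$. In case (b), $\ell_0=\delta^2>\lambda^2$, so the value is $\lambda^2/\delta^2$.
\end{proof}

\begin{theorem}\label{iso}
Every admissible set $C\subset\C$ satisfies $P(C)^2\ge4G(C)Q(C)$.
\end{theorem}

\begin{proof}
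It suffices to treat Jordan domains. Indeed, $P$ and $Q$ are additive over the components $C_j$, and $G(C)\le G(C_j)$. So the inequalities for the components give
$$P(C)^2\ge\sum_jP(C_j)^2\ge4G(C)\sum_j\max(Q(C_j),0)\ge4G(C)Q(C).$$

Let $C$ be a Jordan domain with positively oriented boundary $\Gamma$. The quantities $P,G,Q$ are continuous under translations, so we may assume that $0\notin\Gamma$. We may also assume that $Q>0$ and that $C$ is not a centered disc.

Write $w=re^{i\theta}$, and let $0<r_0<r_1$ be the minimum and the maximum of $r$ on $\Gamma$. Put $\nu=1$ if $0\in C$, and $\nu=0$ otherwise, so that $\oint_\Gamma d\theta=2\pi\nu$. If $\nu=0$, then $r_0<1$, because $Q>0$. By Green's theorem,
$$G=1-\nu+\frac1{2\pi}\oint_\Gamma e^{-r^2}d\theta,\qquad Q=\frac1{2\pi}\oint_\Gamma r^2e^{-r^2}d\theta.$$
Hence, for every $\lambda$,
\begin{equation}\label{deficit}
\lambda P-\lambda^2G-Q=\frac1{2\pi}\oint_\Gamma e^{-r^2}\big(2\lambda\,dl-(\lambda^2+r^2)\,d\theta\big)-\lambda^2(1-\nu).
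\end{equation}

We now choose $\lambda$. For $\lambda\ge0$, the function $\psi_\lambda(r)=(r-\lambda)e^{-r^2/2}$ increases on $[0,r_+(\lambda)]$, where $r_+(\lambda)=\frac12(\lambda+\sqrt{\lambda^2+4})$. After that point it is positive and decreasing. Put
$$b(\lambda)=\min(r_1,r_+(\lambda)),\qquad r_*=(2\nu-1)r_0.$$
The continuous function $\lambda\mapsto\psi_\lambda(r_*)+\psi_\lambda(b(\lambda))$ is negative at $\lambda=r_1$. It is positive at $\lambda=\max(r_*,0)$; when $\nu=0$, this follows from $r_0<\min(r_1,1)$. Fix a zero $\lambda$ between these two points, and put $b=b(\lambda)$ and $\delta=\psi_\lambda(b)$.

Then $b>\max(r_0,\lambda)$ and $\delta>0$. We are in case (a) of Lemma \ref{action} if $\nu=1$, and in case (b) if $\nu=0$. On $[r_0,b]$ we have
$$|\psi_\lambda(r)|\le\delta\le(r+\lambda)e^{-r^2/2}.$$
The first inequality follows from the monotonicity of $\psi_\lambda$. The second holds at both endpoints, and hence on the whole interval by log-concavity. So (\ref{alpha}) defines a continuous function $\alpha:[r_0,b]\to[0,\pi]$ with $\alpha(b)=0$. If $b<r_1$, put $\alpha=0$ on $(b,r_1]$.

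Let
$$\beta(r)=e^{-r^2}\big(\lambda^2+r^2-2\lambda r\c\!\cos\alpha(r)\big),\qquad r_0\le r\le r_1.$$
This function equals $\delta^2$ on $[r_0,b]$ and $\psi_\lambda(r)^2$ on $[b,r_1]$. Extended by $\delta^2$ to $[0,r_0]$, it is Lipschitz and nonincreasing. The form $(\delta^2-\beta)\,d\theta$ vanishes near the origin, so Green's theorem gives
$$\oint_\Gamma(\delta^2-\beta)\,d\theta=\int_C-\beta'(r)\,\frac{dA}r\ge0.$$

By the Cauchy--Schwarz inequality, $dl\ge r\cos\alpha\,d\theta+\sin\alpha\,|dr|$ along $\Gamma$. Moreover, the closed curve $\Gamma$ meets each circle $|w|=r$ with $r_0<r<r_1$ at least twice. Substituting in (\ref{deficit}), we obtain
\begin{align*}
\lambda P-\lambda^2G-Q
&\ge\frac\lambda\pi\oint_\Gamma e^{-r^2}\sin\alpha\,|dr|-\frac1{2\pi}\oint_\Gamma\beta\,d\theta-\lambda^2(1-\nu)\\
&\ge T-\delta^2\nu-\lambda^2(1-\nu).
\end{align*}
The last expression is nonnegative by Lemma \ref{action}. This proves (\ref{bonn}), and so $P\ge\lambda G+Q/\lambda\ge2\sqrt{GQ}$.
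\end{proof}

Theorems \ref{connection} and \ref{iso} together give our main result.

\begin{theorem}\label{psh}
For every $n\ge1$, $u\in\LL(\C^n)$, $s\in\R$ and $t\ge1$,
$$\gamma_n\{u>s+\log t\}\le\gamma_n\{u>s\}^{t^2}.$$
\end{theorem}

The complex S-conjecture is a special case.

\begin{theorem}\label{Sconj}
Let $K\subset\C^n$ be a closed convex rotation invariant set, and let $Z$ be a cylinder with $\gamma_n(Z)=\gamma_n(K)$. Then $\gamma_n(tK)\ge\gamma_n(tZ)$ for $t\ge1$, and $\gamma_n(tK)\le\gamma_n(tZ)$ for $0<t\le1$.
\end{theorem}

\begin{proof}
We may assume that $0<\gamma_n(K)<1$. The Minkowski functional $\|\cdot\|_K$ is then a nonzero complex seminorm, so $u=\log\|\cdot\|_K$ belongs to $\LL(\C^n)$. Theorem \ref{psh} with $s=0$ is the inequality (\ref{S}), which is the first statement. The second follows by applying (\ref{S}) to $tK$, with $1/t$ in place of $t$.
\end{proof}

\noindent{\bf Remark 1.} Rotation invariance enters only through the plurisubharmonicity of $\log\|\cdot\|_K$. The same proof therefore covers all balanced pseudoconvex domains. Origin symmetry would not be enough. For the strip $\{|{\rm Re}\,z_1|\le p\}$, the measure is of order $p$ as $p\to0$, so (\ref{S}) fails for $t>1$ and small $p$. Since the Lelong class is invariant under invertible complex affine maps, Theorem \ref{psh} also holds for every complex affine image of $\gamma_n$ of full rank.

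\medskip

\noindent{\bf Remark 2.} Dimension-free distribution and moment inequalities for polynomials, with non-sharp constants, were proved for general log-concave measures in \cite{CW} and \cite{NSV}. For holomorphic polynomials and Gaussian measure, Theorem \ref{psh} gives the best constants. Let $X$ be a complex normed space. For $f:\C^n\to X$ and $p\ne0$, put $\|f\|_p=(\int\|f\|_X^p\,d\gamma_n)^{1/p}$.

\begin{theorem}\label{poly}
Let $f:\C^n\to X$ be a nonzero holomorphic polynomial of degree at most $d$, where $d\ge1$. Then, for $a>0$ and $t\ge1$,
$$\gamma_n\{\|f\|_X>t^da\}\le\gamma_n\{\|f\|_X>a\}^{t^2}.$$
Moreover, for nonzero $p,q$ with $-2/d<p<q$,
$$\|f\|_q\le\frac{\Gamma(1+dq/2)^{1/q}}{\Gamma(1+dp/2)^{1/p}}\,\|f\|_p.$$
Both inequalities are equalities for $f(z)=z_1^d$.
\end{theorem}

\begin{proof}
The first statement is Theorem \ref{psh} for $u=\frac1d\log\|f\|_X$. Regard $Y=\|f\|_X^{1/d}$ as a random variable on $(\C^n,\gamma_n)$. It is almost surely positive, and the function $-r^{-2}\log\gamma_n\{Y>r\}$ is nondecreasing in $r$. In particular, $Y$ has finite moments of all orders greater than $-2$.

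Choose $c>0$ so that $W=c|z_1|$ satisfies $\Ex W^{dp}=\Ex Y^{dp}$, and put $h(r)=\gamma_n\{Y>r\}-e^{-r^2/c^2}$. For nonzero $k>-2$,
$$\frac{\Ex Y^k-\Ex W^k}{k}=\int_0^\infty r^{k-1}h(r)\,dr.$$
This integral vanishes for $k=dp$. By the monotonicity noted above, there is $\rho\in(0,\infty)$ such that $h\ge0$ on $(0,\rho)$ and $h\le0$ on $(\rho,\infty)$. Hence
$$\int_0^\infty r^{dq-1}h(r)\,dr=\int_0^\infty\big(r^{d(q-p)}-\rho^{d(q-p)}\big)r^{dp-1}h(r)\,dr\le0.$$
For either sign of $q$, this means that $\|f\|_q\le(\Ex W^{dq})^{1/q}$. It remains to note that $\Ex|z_1|^k=\Gamma(1+k/2)$.
\end{proof}

For homogeneous scalar polynomials and $p=2$, the moment inequality is contained in the theorem of Lieb and Solovej \cite{LS}. For $d=1$, Theorem \ref{poly} gives the best constants in the Kahane--Khinchine inequality for complex Gaussian sums in an arbitrary complex normed space.

\end{document}
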